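\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
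\DeclareMathOperator{\vol}{vol}

\title{Birch's theorem over function fields at the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a curve over $\Fq$. We prove the Hardy--Littlewood asymptotic formula for every nonsingular form over $K$ of degree $d$ in $n>2d$ variables, provided that $q$ is prime to $d$ and larger than an explicit function of $d$. For smooth complete intersections of $R$ forms of degree $d$ the range is $n\geq(2d+1)R$. The Hasse principle, weak approximation and Manin's asymptotic follow in the same range.

The main step is a sharp bound for the dimension of the set of frequencies whose phase function has a large critical locus. It holds in every characteristic, and is proved by comparing $d$ degenerations of the critical equations.
\end{abstract}

\maketitle

\tableofcontents

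\section{Introduction}

\subsection{Overview}
Let $F$ be a nonsingular form of degree $d$ in $n$ variables over $\Fq[t]$. There are about $q^{ne}$ vectors $x\in\Fq[t]^n$ of degree at most $e$, and $F(x)$ lies in a set of about $q^{de}$ polynomials. One therefore expects about $q^{(n-d)e}$ solutions of $F(x)=0$, with a leading constant given by a product of local densities.

The circle method writes the number of solutions as an average of exponential sums of length about $q^{ne}$. If each sum on the minor arcs had square-root cancellation, the expected formula would follow as soon as $n/2<n-d$, that is, for $n>2d$. This threshold is the \emph{square-root barrier}. It is also where linear subspaces begin to interfere: for even $n\leq 2d$, the diagonal zeros of $\sum_{i\leq n/2}(x_i^d-y_i^d)$ are already at least as numerous, in order of magnitude, as the expected main term.

It is a long-standing problem to prove the formula for all nonsingular forms with $n>2d$. Birch's theorem over $\mathbb{Z}$ \cite{Bir62} and Lee's analogue over $\Fq[t]$ \cite{Lee11} both require $n>(d-1)2^d$. We solve the problem over global function fields whose field of constants is large and has characteristic prime to $d$. For hypersurfaces, our results specialize as follows.

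\begin{thm*}
Let $d\geq2$, and let $K$ be a global function field with field of constants $\Fq$, where $q$ is prime to $d$ and
\[q>(4d^2+5d)^{2d^2(2d+1)}.\]
Let $X\subset\PP^{n-1}_K$ be a smooth hypersurface of degree $d$ with $n>2d$. Then $X$ satisfies the Hasse principle and weak approximation, and the number of points of $X(K)$ of height $q^e$ is
\[c_X\,q^{(n-d)e}+O\big(q^{(n-d-\eta)e}\big)\]
for some $\eta>0$. The constant $c_X$ is an explicit multiple of the product of the local densities.
\end{thm*}

\subsection{Main results}
For a form $\Phi$ on a vector space, let $c(\Phi)$ be the codimension of the locus where all partial derivatives of $\Phi$ vanish. We measure the nondegeneracy of a system of forms by the following standard variant of Birch's invariant.

\begin{defn}
The \emph{rank} of a system $F=(F_1,\dots,F_R)$ of forms of degree $d$ over a field is
\[\rk F:=\min_{\lambda\neq0}c(\lambda_1F_1+\dots+\lambda_RF_R),\]
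where the $\lambda_i$ range over an algebraic closure.
\end{defn}

A single nonsingular form in $n$ variables, of degree prime to the characteristic, has rank $n$.

\subsubsection{First main theorem}
Let $C$ be a smooth connected projective curve of genus $g$ over an algebraically closed field. Let $F$ be a system of $R$ forms of degree $d$ in $n$ variables whose coefficients are sections of a line bundle $\cN$. For a line bundle $L$ on $C$, the system defines a polynomial map
\[F:V_L:=H^0(C,L)^n\longrightarrow W_L:=H^0(C,L^d\otimes\cN)^R.\]
Each $\alpha\in W_L^\vee$ gives a form $\Phi_\alpha:=\alpha\circ F$ on $V_L$. In the circle method, $\alpha$ is a frequency and $\Phi_\alpha$ is its phase function. For an integer $c\geq 0$, put
\[\cB_c(L):=\{\alpha\in W_L^\vee\mid c(\Phi_\alpha)\leq c\}.\]

\begin{thm}[= Theorem \ref{thm: global}]\label{intro: global}
Suppose that $F$ has rank at least $B\geq1$ at some point of $C$. There is a constant $\kappa$ such that
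\[\dim\cB_c(L)\leq\frac{Rd}{B}\,c+\kappa\]
for all $c\geq 0$ and all $L$ of degree at least $2g$.
\end{thm}

There is no hypothesis on the characteristic. For a single nonsingular form the slope $d/n$ cannot be improved (Remark \ref{rem: sharp}).

\subsubsection{Background on the circle method over function fields}
Lee \cite{Lee11} transferred Birch's argument to $\Fq[t]$ in characteristic greater than $d$. The method was developed further by Browning--Vishe \cite{BV17} and Browning--Sawin \cite{BS20}, and for curves of higher genus by Hase-Liu \cite{HL24}. These works use Weyl differencing, which costs a factor exponential in $d$. More is known for cubic forms: Browning and Vishe \cite{BV15} treat eight variables over $\Fq(t)$, and Tian \cite{Tia17} obtains the Hasse principle in six variables by geometric means.

The closest antecedent of this paper is the work of Sawin \cite{Saw24}. Building on an idea of Pugin \cite{Pug11}, he regards a minor arc sum as a complete exponential sum over $\Fq$ and applies a theorem of Katz \cite{Kat99}, which saves a factor $q^{c(\Phi_\alpha)/2}$. For the Fermat form he bounds $c(\Phi_\alpha)$ by a tangent space calculation, and so reaches $n>2d$ when the characteristic and $q$ are large.

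We take from Sawin this use of Katz's theorem. The new ingredient is Theorem \ref{intro: global}, which applies to arbitrary forms. It says that there are roughly at most $q^{Rdc/B}$ frequencies with $c(\Phi_\alpha)=c$, and Katz's saving outweighs this number precisely when $B>2Rd$. We know of no earlier asymptotic formula for arbitrary nonsingular forms in which the number of variables is linear in the degree.

\subsubsection{Second main theorem}\label{sssec: setup}
Now let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\Fq$, with function field $K$. Let $F$ be a system of $R$ forms of degree $d\geq 2$ in $n$ variables over $K$, with $\rk F\geq B$. Fix a finite set $S$ of places such that, at each $v\notin S$, the system $F$ is integral and its reduction has rank at least $B$. Such a set exists by Lemma \ref{lem: cones}(iii).

For each $v\in S$ fix a ball $\Omega_v\subset K_v^n$. Given a divisor $D=\sum D_v\,v$ with support disjoint from $S$, put $\Omega_v:=\pi_v^{-D_v}\cO_v^n$ for $v\notin S$. For $y\in K^R$, define
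\begin{align*}
N(D,y)&:=\#\{x\in K^n\mid F(x)=y,\ x\in\Omega_v\text{ for all }v\},\\
\sigma_v(D,y)&:=\lim_{m\to\infty}q_v^{Rm}\vol\{x\in\Omega_v\mid \ord_v(F(x)-y)\geq m\}.
\end{align*}

\begin{thm}[= Theorem \ref{thm: asymptotic}]\label{intro: asymptotic}
Suppose that $B>2Rd$, that $q$ is prime to $d$, and that
\begin{equation}\label{eq: q large}
q>(4d^2+5d)^{2Rd^2n/(B-2Rd)}.
\end{equation}
Then the limits $\sigma_v(D,y)$ exist, their product converges absolutely, and there is $\eta>0$ such that
\[N(D,y)=q^{(n-R)(1-g)}\prod_v\sigma_v(D,y)+O\big(q^{(n-Rd-\eta)\deg D}\big)\]
as $\deg D\to\infty$, uniformly in $D$ and $y$.
\end{thm}

\subsubsection{Rational points}
Taking $y=0$ gives the following statement. Its case $R=1$ is the theorem of the overview.

\begin{thm}[= Theorems \ref{thm: weak approximation} and \ref{thm: Manin}]\label{intro: points}
Let $X\subset\PP^{n-1}_K$ be a smooth complete intersection of $R$ hypersurfaces of degree $d\geq2$. Suppose that $n\geq(2d+1)R$, that $q$ is prime to $d$, and that
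\[q>(4d^2+5d)^{2d^2(2d+1)R^2}.\]
Then $X$ satisfies the Hasse principle and weak approximation. Moreover, the number of points of $X(K)$ of height $q^e$ is $c_Xq^{(n-Rd)e}+O(q^{(n-Rd-\eta)e})$ for some $\eta>0$, with $c_X$ given by \eqref{eq: constant}.
\end{thm}

\subsection{Scope of the results}

\subsubsection{Local-global principles}
The Tsen--Lang theorem provides a rational point on $X$ when $n>Rd^2$. For smaller $n$ there can be local obstructions, and Theorem \ref{intro: points} says that down to $n=(2d+1)R$ there are no others. The counting statement is the asymptotic predicted by Manin and Peyre; see \cite{Pey12} for their conjecture over function fields. No exceptional set has to be removed.

\subsubsection{Hypotheses on the constant field}
The lower bound on $q$ depends neither on the curve nor on the coefficients of $F$, and the characteristic may be smaller than $d$. The bound is needed to absorb constants that grow exponentially with $\deg D$. Our argument gives nothing for small $q$ or over number fields, and we do not treat forms of unequal degrees.

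\subsection{Structure of the paper}
Section \ref{sec: notation} fixes notation.

Section \ref{sec: local} proves the dimension bound over a formal disc. This is the heart of the argument.

Section \ref{sec: global} deduces Theorem \ref{intro: global} and draws the two consequences needed on the minor arcs.

Section \ref{sec: circle} carries out the circle method and proves Theorem \ref{intro: asymptotic}.

Section \ref{sec: points} proves Theorem \ref{intro: points}.

Appendix \ref{sec: appendix} collects the standard facts that we use about cones, degrees and exponential sums.

\section{Notation and conventions}\label{sec: notation}

\subsection{Forms}
Throughout, $d\geq2$ and $n,R,B\geq1$ are integers, and
\[\theta:=Rd/B.\]
The letter $k$ denotes an algebraically closed field, which is $\overline{\mathbb{F}}_q$ whenever $\Fq$ is present. A \emph{cone} in a $k$-vector space is a nonempty Zariski closed subset stable under scaling. For a form $\Phi$ of degree $d$, possibly zero, $\Crit\Phi$ is the cone $\{\nabla\Phi=0\}$, and $c(\Phi)$ is its codimension. We write $\lambda\cdot F$ for $\sum\lambda_iF_i$, and $[t^j]f$ for the coefficient of $t^j$ in a power series $f$.

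\subsection{Function fields}
For a place $v$ of $K$, we write $K_v$, $\cO_v$, $\pi_v$ and $\mathbb{F}_v$ for the completion, its valuation ring, a fixed uniformizer and the residue field. We put $q_v:=\#\mathbb{F}_v$ and identify $\cO_v$ with $\mathbb{F}_v[[\pi_v]]$. The order of a vector is the least order of its coordinates, and a vector is \emph{primitive} if it has order $0$. A \emph{ball} is a coset of $\pi_v^m\cO_v^n$ for some $m\in\mathbb{Z}$. Haar measure is normalized by $\vol(\cO_v^n)=1$. We fix a nontrivial additive character $\psi$ of $\Fq$.

\subsection{Constants}
Implied constants may depend on $K$, $F$, $S$ and the balls $\Omega_v$ for $v\in S$. They never depend on $D$ or $y$.

\section{The local estimate}\label{sec: local}

\subsection{Stating the estimate}
In this section, $F$ is a system of $R$ forms of degree $d$ in $n$ variables over $k[[t]]$, whose reduction $\bar F$ modulo $t$ has rank at least $B$. Fix $s\geq0$ and power series $u_0,\dots,u_s$ with $u_i\equiv t^i\pmod{t^{i+1}}$. For
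\[\alpha=(\alpha_0,\dots,\alpha_{ds})\in\cA:=(k^R)^{ds+1},\]
define a form in $x=(x_0,\dots,x_s)\in(k^n)^{s+1}$ by
\[\Psi_\alpha(x):=\sum_{j=0}^{ds}[t^j]\,(\alpha_j\cdot F)(u_0x_0+\dots+u_sx_s).\]
By Lemma \ref{lem: cones}(ii), the set $\cA_c:=\{\alpha\in\cA\mid c(\Psi_\alpha)\leq c\}$ is a cone.

\begin{prop}\label{prop: local}
For every $c\geq0$, we have $\dim\cA_c\leq\theta c+Rd^2$.
\end{prop}

\subsection{Proof strategy}
We degenerate $\cA_c$ by giving $\alpha_j$ a weight that is quadratic in $j$, and we show that every point of the limit has few nonzero coordinates. To see this we degenerate the critical equations as well, in $d$ different ways, all compatible with the one degeneration of $\cA_c$. In each of them the equations decouple into copies of $\nabla(\alpha_j\cdot\bar F)=0$, where $j$ runs through one residue class modulo $d$.

\begin{rem}
Convex weights are the classical means of degenerating a rational normal curve to a chain of lines. When $F=x^2$ and $u_i=t^i$, the cone $\cA_c$ consists of Hankel matrices of rank at most $c$, whose Gr\"obner degenerations are well known; see \cite{Con98}.
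\end{rem}

\subsection{Weights}
The gradient of $\Psi_\alpha$ with respect to the block of variables $x_i$ is
\begin{equation}\label{eq: gradient}
G_i(\alpha,x)=\sum_{j=0}^{ds}[t^j]\Big(u_i\,\nabla(\alpha_j\cdot F)(u_0x_0+\dots+u_sx_s)\Big)\in k^n.
\end{equation}
Each monomial of $G_i$ is the product of a coordinate of some $\alpha_j$ with coordinates of some $x_{a_1},\dots,x_{a_{d-1}}$. We call $(j;a_1,\dots,a_{d-1})$ its \emph{type}. Since $t^a$ divides $u_a$, only types with
\[\varepsilon:=j-i-(a_1+\dots+a_{d-1})\geq0\]
occur in $G_i$.

Let $r\in\{0,\dots,d-1\}$, and let $T$ be a positive integer. Give the coordinates of $\alpha_j$ and of $x_a$ the respective weights
\[\omega_j:=Tj-j^2,\qquad \rho_a^{(r)}:=da^2-2ra-Ta.\]
A monomial of $G_i$ of type $(j;a_1,\dots,a_{d-1})$ then has weight
\begin{equation}\label{eq: weight}
T(i+\varepsilon)+Q,\qquad\text{where}\quad Q:=\sum_{l=1}^{d-1}(da_l^2-2ra_l)-j^2.
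\end{equation}
We fix $T$ larger than $2|Q|$ for all of the finitely many types and all $r$. Note that $\omega_j$ does not depend on $r$.

\begin{lem}\label{lem: initial}
Let $0\leq i\leq s-r$, and put $a:=i+r$. Let $w_i$ be the weight \eqref{eq: weight} of the type $(da-r;a,\dots,a)$. Then
\[G_i(\alpha,x)=\nabla(\alpha_{da-r}\cdot\bar F)(x_a)+(\text{terms of weight greater than }w_i).\]
\end{lem}

\begin{proof}
We have $da-r=i+(d-1)a$. So this index lies between $0$ and $ds$, and the type $(da-r;a,\dots,a)$ has $\varepsilon=0$. By \eqref{eq: gradient}, the part of $G_i$ of this type is
\[[t^{i+(d-1)a}]\Big(u_iu_a^{d-1}\,\nabla(\alpha_{da-r}\cdot F)(x_a)\Big)=\nabla(\alpha_{da-r}\cdot\bar F)(x_a).\]
By the choice of $T$, every type with $\varepsilon>0$ has weight greater than $w_i$.

Consider a type with $\varepsilon=0$, and write $a_l=a+b_l$. Then $j=da-r+\sum b_l$, and the weight of this type minus $w_i$ equals
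\[2(da-r)\sum b_l+d\sum b_l^2-2(da-r)\sum b_l-\Big(\sum b_l\Big)^2=d\sum b_l^2-\Big(\sum b_l\Big)^2.\]
There are $d-1$ numbers $b_l$, so by the Cauchy--Schwarz inequality this is at least $\sum b_l^2$. It is therefore positive unless all the $b_l$ vanish.
\end{proof}

\subsection{Proof of Proposition \ref{prop: local}}

\subsubsection{The limit cone}
For $\tau\in k^\times$ and $\beta\in\cA$, write $\tau*\beta:=(\tau^{\omega_j}\beta_j)_j$. Let $Y\subset\A^1\times\cA$ be the closure of
\[Y^\circ:=\{(\tau,\beta)\mid\tau\neq0,\ \tau*\beta\in\cA_c\}\simeq\mathbb{G}_m\times\cA_c,\]
and let $Y_0\subset\cA$ be its fibre over $\tau=0$. Every irreducible component of $\cA_c$ contains $0$, so every irreducible component of $Y$ contains $(0,0)$. Hence
\begin{equation}\label{eq: limit}
\dim Y_0\geq\dim Y-1=\dim\cA_c.
\end{equation}

\subsubsection{One residue class}
Fix $r\in\{0,\dots,d-1\}$. We claim that every $\beta\in Y_0$ satisfies
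\begin{equation}\label{eq: one class}
\#\{a\mid r\leq a\leq s,\ \beta_{da-r}\neq0\}\leq c/B.
\end{equation}
Write $\tau*x:=(\tau^{\rho_a^{(r)}}x_a)_a$, and for $0\leq i\leq s-r$ set
\[H_i(\tau,\beta,x):=\tau^{-w_i}G_i(\tau*\beta,\tau*x).\]
By Lemma \ref{lem: initial}, $H_i$ is a polynomial in $(\tau,\beta,x)$. It is homogeneous of degree $d-1\geq1$ in $x$. Let $Z(\tau,\beta)\subset(k^n)^{s+1}$ be the cone on which all the $H_i(\tau,\beta,-)$ vanish.

If $(\tau,\beta)\in Y^\circ$, then $Z(\tau,\beta)$ contains the preimage of $\Crit\Psi_{\tau*\beta}$ under the linear automorphism $x\mapsto\tau*x$. So it has codimension at most $c$. By Lemma \ref{lem: cones}(ii), the same holds for every $(\tau,\beta)\in Y$.

On the other hand, Lemma \ref{lem: initial} gives
\[Z(0,\beta)=\{x\mid x_a\in\Crit(\beta_{da-r}\cdot\bar F)\text{ for }r\leq a\leq s\}.\]
This is a product, and its codimension is $\sum_{a=r}^s c(\beta_{da-r}\cdot\bar F)$. Each $a$ with $\beta_{da-r}\neq0$ contributes at least $B$ to the sum. This proves \eqref{eq: one class}.

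\subsubsection{Finishing the proof}
Every $j$ with $d^2\leq j\leq ds$ can be written as $da-r$ with $0\leq r\leq d-1$ and $r\leq a\leq s$, by taking $a=\lceil j/d\rceil$. Summing \eqref{eq: one class} over $r$, we find that each $\beta\in Y_0$ has at most $dc/B+d^2$ nonzero entries $\beta_j\in k^R$. Thus $Y_0$ lies in a finite union of linear subspaces of dimension at most $\theta c+Rd^2$. The proposition follows from \eqref{eq: limit}.\qed

\section{The global estimate}\label{sec: global}

\subsection{Stating the estimate}
Let $C$ be a smooth connected projective curve of genus $g$ over $k$. Let $F$ be a system of $R$ forms of degree $d$ in $n$ variables with coefficients in $H^0(C,\cN)$. Assume that the value of $F$ at some point $P\in C(k)$ has rank at least $B$. In particular $\cN$ has a nonzero section, so $\deg\cN\geq0$. We keep the notation $V_L$, $W_L$, $\Phi_\alpha$ and $\cB_c(L)$ of the introduction. By Lemma \ref{lem: cones}(ii), $\cB_c(L)$ is a cone.

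\begin{thm}\label{thm: global}
For every line bundle $L$ of degree $\ell\geq2g$ and every $c\geq0$,
\[\dim\cB_c(L)\leq\theta c+\kappa,\qquad\text{where}\quad\kappa:=R\big(d^2+(2d-1)g+\deg\cN\big).\]
\end{thm}

\begin{proof}
Choose a local parameter $t$ at $P$, and trivialize $L$ and $\cN$ near $P$. Put $s:=\ell-2g$. By Riemann--Roch, the Taylor expansion maps
\[H^0(L)\to k[t]/(t^{s+1}),\qquad H^0(L^d\otimes\cN)\to k[t]/(t^{ds+1})\]
are surjective. The first provides sections $u_0,\dots,u_s$ of $L$ with $u_i\equiv t^i\pmod{t^{i+1}}$. The second embeds the space $\cA$ of Section \ref{sec: local} in $W_L^\vee$, with codimension
\[R\big(d\ell+\deg\cN+1-g-(ds+1)\big)=R\big((2d-1)g+\deg\cN\big).\]
For $\alpha\in\cA$, the form $\Psi_\alpha$ is the composite of $\Phi_\alpha$ with the linear map $x\mapsto\sum u_ix_i$. Hence $c(\Psi_\alpha)\leq c(\Phi_\alpha)$ by Lemma \ref{lem: cones}(i), and so $\cB_c(L)\cap\cA\subset\cA_c$. Applying the same lemma to the cone $\cB_c(L)$, we obtain
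\[\dim\cB_c(L)\leq\dim\cA_c+R\big((2d-1)g+\deg\cN\big).\]
Now use Proposition \ref{prop: local}.
\end{proof}

\subsection{Major and minor frequencies}
Fix $L$ of degree $\ell\geq2g$. Put $\cM:=L^d\otimes\cN$ and $h:=\ell-2g$.

\begin{defn}
A functional $\alpha\in W_L^\vee$ is \emph{supported on} an effective divisor $Z$ if it vanishes on $H^0(\cM(-Z))^R$. It is \emph{major} if it is supported on a divisor of degree at most $h$, and \emph{minor} otherwise.
\end{defn}

\begin{lem}\label{lem: support}
If $\alpha$ is major, then among the divisors of degree at most $h$ supporting $\alpha$ there is a smallest one, $Z_\alpha$.
\end{lem}

\begin{proof}
Let $Z_1$ and $Z_2$ be two such divisors. In the exact sequence
\[0\to\cM(-\max(Z_1,Z_2))\to\cM(-Z_1)\oplus\cM(-Z_2)\to\cM(-\min(Z_1,Z_2))\to0,\]
the first term has degree at least $2\ell-2h=4g$, so its $H^1$ vanishes. The second map is therefore surjective on global sections, and $\alpha$ is supported on $\min(Z_1,Z_2)$.
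\end{proof}

\begin{rem}\label{rem: sharp}
Suppose that $R=1$ and $B=n$. Let $Z$ be a reduced divisor of degree $m\leq h/d$. If $\alpha$ is supported on $(d-1)Z$, then $\Crit\Phi_\alpha$ contains $H^0(L(-Z))^n$, so $c(\Phi_\alpha)\leq nm$. As $Z$ varies, these $\alpha$ form a family of dimension $dm$. Hence the slope $\theta=d/n$ in Theorem \ref{thm: global} is optimal.
\end{rem}

Theorem \ref{thm: global} concerns families of frequencies, but it also bounds $c(\Phi_\alpha)$ for each individual minor $\alpha$.

\begin{cor}\label{cor: minor}
If $\alpha$ is minor, then $\theta\,c(\Phi_\alpha)\geq\ell/d-2g-\kappa$.
\end{cor}

\begin{proof}
Put $b:=\lfloor h/d\rfloor$ and $L':=L(-bP)$, so that $\deg L'\geq2g$. For $u\in H^0(\cO_C(bP))$, define $\alpha_u\in W_{L'}^\vee$ by $\alpha_u(w):=\alpha(u^dw)$. Then $\Phi_{\alpha_u}(z)=\Phi_\alpha(uz)$. By Lemma \ref{lem: cones}(i), $\alpha_u$ lies in $\cB_c(L')$ for $c:=c(\Phi_\alpha)$.

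If $\alpha_u=0$ for some $u\neq0$, then $\alpha$ is supported on the zero divisor of the section $u^d$. That divisor has degree $db\leq h$, which is impossible because $\alpha$ is minor. So the fibre over $0$ of the morphism $u\mapsto\alpha_u$ is a single point, and its image has dimension $h^0(\cO_C(bP))$. Theorem \ref{thm: global} for $L'$ now gives
\[\theta c+\kappa\geq h^0(\cO_C(bP))\geq b+1-g\geq\ell/d-2g.\qedhere\]
\end{proof}

\subsection{Counting frequencies}
Suppose now that $C$, $\cN$, $F$ and $L$ are defined over $\Fq$. The point $P$ need not be rational.

\begin{cor}\label{cor: count}
Assume that $\theta\leq1$, and put $\nu:=\dim V_L$. For $0\leq c\leq\nu$,
\[\#\cB_c(L)(\Fq)\leq d^{\nu}q^{\theta c+\kappa}.\]
\end{cor}

\begin{proof}
We work over $k$. The set
\[\cI:=\{(z,\alpha)\in V_L\times W_L^\vee\mid z\in\Crit\Phi_\alpha\}\]
is cut out by $\nu$ equations of degree at most $d$. Let $\cI_{c'}$ be its locally closed subset where $c(\Phi_\alpha)=c'$. By Theorem \ref{thm: global},
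\[\dim\cI_{c'}\leq\theta c'+\kappa+\nu-c'.\]

Let $\Lambda\subset V_L$ be a general affine subspace of dimension $c$, defined over $k$. It meets $\Crit\Phi_\alpha$ for each of the finitely many $\alpha\in\cB_c(L)(\Fq)$, since these cones have codimension at most $c$. It is also the intersection of $\nu-c$ general affine hyperplanes, so for $c'>c$ we have
\[\dim\big(\cI_{c'}\cap(\Lambda\times W_L^\vee)\big)\leq\theta c'+\kappa-(c'-c)\leq\theta c+\kappa.\]

Let $Y$ be the closure of the image of $\cI\cap(\Lambda\times W_L^\vee)$ in $W_L^\vee$. It contains $\cB_c(L)(\Fq)$. The strata with $c'\leq c$ map into $\cB_c(L)$, and the others have just been bounded, so $\dim Y\leq\theta c+\kappa$. By Lemma \ref{lem: degrees}(i) and (ii), $\deg Y\leq d^\nu$. We conclude by Lemma \ref{lem: degrees}(iii).
\end{proof}

\section{The circle method}\label{sec: circle}

\subsection{Stating the asymptotic formula}
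We return to the setting of \S\ref{sssec: setup}.

\begin{thm}\label{thm: asymptotic}
Suppose that $B>2Rd$, that $q$ is prime to $d$, and that \eqref{eq: q large} holds. Then the limits $\sigma_v(D,y)$ exist, $\sum_v|\sigma_v(D,y)-1|$ converges, and there is $\eta>0$ such that
\[N(D,y)=q^{(n-R)(1-g)}\prod_v\sigma_v(D,y)+O\big(q^{(n-Rd-\eta)\deg D}\big)\]
as $\deg D\to\infty$.
\end{thm}

The proof occupies the rest of this section. Put $\gamma:=B/(2Rd)-1>0$. Then $\frac12-\theta=\gamma\theta$, and \eqref{eq: q large} reads
\begin{equation}\label{eq: gamma}
(4d^2+5d)^n<q^{\gamma/d}.
\end{equation}

\subsection{Reducing to exponential sums}

\subsubsection{Line bundles}
For $v\in S$, write $\Omega_v=\xi_v+\pi_v^{E_v}\cO_v^n$. Choose an integer $M_v$ such that the polynomials $\pi_v^{M_v}F(\xi_v+\pi_v^{E_v}z)$ in $z$ have coefficients in $\cO_v$. For $v\notin S$, put $\xi_v:=0$ and $E_v:=M_v:=0$. This defines divisors $E$ and $M$ that do not depend on $D$ or $y$. Set
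\[L:=\cO_C(D-E),\qquad\cN:=\cO_C(M+dE),\qquad\cM:=L^d\otimes\cN=\cO_C(dD+M).\]
The coefficients of $F$ are sections of $\cN$, and $F$ has rank at least $B$ at every geometric point outside $S$. So Section \ref{sec: global} applies, with $\kappa$ independent of $D$ and $y$. We write $V$ and $W$ for the $\Fq$-vector spaces $H^0(C,L)^n$ and $H^0(C,\cM)^R$, and $\ell:=\deg L=\deg D+O(1)$.

\subsubsection{Local equations}
For each place $v$, define
\[f_v(z):=\pi_v^{dD_v+M_v}\big(F(\xi_v+\pi_v^{E_v-D_v}z)-y\big).\]
Its part of degree $d$ is $F_v:=\pi_v^{M_v+dE_v}F$, which is independent of $D$ and $y$, and equals $F$ for $v\notin S$. All coefficients of $f_v$ lie in $\cO_v$, except possibly for the constant term. The constant term is integral for almost all $v$, and it is integral for all $v$ exactly when $y\in W$.

If the constant term of some $f_v$ is not integral, then $\sigma_v(D,y)=0$ and $N(D,y)=0$. So it is enough to prove the asymptotic formula for $y\in W$.

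\subsubsection{Orthogonality}
Assume that $y\in W$ and $\ell\geq2g$. Since $H^1(C,L)=0$, the vectors $x\in K^n$ that lie in every $\Omega_v$ form a coset $x^0+V$. On this coset $F(x)-y$ takes values in $W$. Therefore
\begin{equation}\label{eq: orthogonality}
N(D,y)=q^{\dim V-\dim W}\sum_{\alpha\in W^\vee}\mathcal{S}(\alpha),\qquad
\mathcal{S}(\alpha):=\frac1{\#V}\sum_{z\in V}\psi\big(\alpha(F(x^0+z)-y)\big).
\end{equation}
Each homogeneous part of $z\mapsto F(x^0+z)-y$ is a polynomial map from $V$ to $W$, by the integrality of the $f_v$. So the phase in $\mathcal{S}(\alpha)$ is a polynomial of degree at most $d$ whose part of degree $d$ is $\Phi_\alpha$. By Riemann--Roch,
\begin{equation}\label{eq: RR}
\dim V-\dim W=n\ell-R\deg\cM+(n-R)(1-g)=(n-Rd)\deg D+O(1).
\end{equation}

We call $\alpha\in W^\vee$ major or minor according to its extension to $k$. If $\alpha$ is major, then $Z_\alpha$ is Galois invariant, and so is a divisor on $C$.

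\subsection{The minor arcs}

\begin{prop}\label{prop: minor arcs}
There is $\eta_1>0$ such that $\sum_{\alpha\text{ minor}}|\mathcal{S}(\alpha)|\ll q^{-\eta_1\ell}$.
\end{prop}

\begin{proof}
Put $\nu:=\dim V\leq n(\ell+1)$. By Theorem \ref{thm: Katz},
\[|\mathcal{S}(\alpha)|\leq(4d+5)^\nu q^{-c(\Phi_\alpha)/2}.\]
Group the minor $\alpha$ according to the value $c$ of $c(\Phi_\alpha)$. By Corollary \ref{cor: minor}, only values with $\theta c\geq\ell/d-2g-\kappa$ occur. By Corollary \ref{cor: count}, each value contributes at most
\[d^\nu q^{\theta c+\kappa}\,(4d+5)^\nu q^{-c/2}=(4d^2+5d)^\nu q^{\kappa-\gamma\theta c}.\]
Summing the geometric series gives a total of $O\big((4d^2+5d)^{n\ell}q^{-\gamma\ell/d}\big)$. Now use \eqref{eq: gamma}.
\end{proof}

\subsection{The singular series}
In this subsection $D$ and $y$ are arbitrary, and $v$ is a place at which $f_v$ is integral. For $m\geq1$, define
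\[A_v(m):=\sum_\chi q_v^{-nm}\sum_{z\in(\cO_v/\pi_v^m)^n}\chi(f_v(z)),\]
where $\chi$ runs over the characters of $(\cO_v/\pi_v^m)^R$ that do not factor through $(\cO_v/\pi_v^{m-1})^R$. Put $A_v(0):=1$. By orthogonality,
\begin{equation}\label{eq: partial sums}
\sum_{j=0}^mA_v(j)=q_v^{Rm}\vol\{z\in\cO_v^n\mid\ord_vf_v(z)\geq m\}.
\end{equation}
Fix an embedding of $\mathbb{F}_v$ in $k$, so that $\cO_v\subset k[[\pi_v]]$.

\begin{lem}\label{lem: gradient}
There is an integer $\mu_v\geq0$, depending only on $F_v$ and equal to $0$ for $v\notin S$, with the following property. For every primitive $b\in\cO_v^R$ there is an $n\times B$ matrix $U$ over $k[[\pi_v]]$ such that
\[\ord\nabla(b\cdot F_v)(Uw)\leq\mu_v+(d-1)\ord w\qquad\text{for all nonzero }w\in k[[\pi_v]]^B.\]
\end{lem}

\begin{proof}
By homogeneity, it suffices to treat primitive $w$. If $v\notin S$, the reduction of $b\cdot F_v$ has a critical cone of codimension at least $B$ in $k^n$. Take for the columns of $U$ a basis of a $B$-dimensional subspace meeting this cone only at $0$.

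Let $v\in S$, and fix $b$. Since $\rk F\geq B$ and $K_v$ is infinite, there is a matrix $U$ over $\cO_v$ such that the $n$ components of $\nabla(b\cdot F_v)(Uw)$ have no common zero $w\neq0$ over $\overline{K}_v$. Let $I(b)\subset\cO_v[w]$ be the homogeneous ideal that they generate. By the Nullstellensatz there are $a$ and $\mu$ such that, in degree $a$,
\[\pi_v^\mu\,\cO_v[w]_a\subset I(b)_a.\]
If $b'\equiv b\pmod{\pi_v^{\mu+1}}$, and $I(b')$ is defined with the same $U$, then
\[\pi_v^\mu\,\cO_v[w]_a\subset I(b')_a+\pi_v^{\mu+1}\cO_v[w]_a.\]
Hence $\pi_v^\mu\,\cO_v[w]_a\subset I(b')_a$ by Nakayama's lemma. Evaluating at a primitive $w$ shows that $\nabla(b'\cdot F_v)(Uw)$ has order at most $\mu$. The set of primitive $b$ is compact, so finitely many of these neighbourhoods cover it. Let $\mu_v$ be the largest of the corresponding values of $\mu$.
\end{proof}

\begin{lem}\label{lem: local sums}
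For $m\geq1$, we have $|A_v(m)|\leq q_v^{B\mu_v/2}\,q_v^{-1-\gamma m/2}$.
\end{lem}

\begin{proof}
Fix a nontrivial additive character $\psi_v$ of $\mathbb{F}_v$. Each $\chi$ in the definition of $A_v(m)$ has the form $\chi(u)=\psi_v([\pi_v^{m-1}](b\cdot u))$ for a primitive $b\in\cO_v^R$. The inner sum is thus a complete exponential sum in $nm$ variables over $\mathbb{F}_v$. The part of degree $d$ of its phase is $\Phi(z)=[\pi_v^{m-1}](b\cdot F_v)(z)$, and
\[\Crit\Phi=\{z\in(k[\pi_v]/\pi_v^m)^n\mid\nabla(b\cdot F_v)(z)\equiv0\bmod\pi_v^m\}.\]

Put $s:=\lceil m/(d-1)\rceil$. We claim that $c(\Phi)\geq B(s-\mu_v)$, and may assume that $s>\mu_v$. Take $U$ as in Lemma \ref{lem: gradient}. If $w\in k[\pi_v]^B$ is nonzero of degree less than $s-\mu_v$, then
\[\ord\nabla(b\cdot F_v)(Uw)\leq\mu_v+(d-1)(s-\mu_v-1)\leq(d-1)(s-1)<m.\]
So on a vector space of dimension $B(s-\mu_v)$, the preimage of $\Crit\Phi$ under $w\mapsto Uw$ is $\{0\}$. The claim follows from Lemma \ref{lem: cones}(i).

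There are at most $q_v^{Rm}$ characters $\chi$, so Theorem \ref{thm: Katz} gives
\[|A_v(m)|\leq(4d+5)^{nm}\,q_v^{Rm-B(s-\mu_v)/2}.\]
Since $ds\geq m+1$, we have $Bs/2=R(1+\gamma)ds\geq Rm+1+\gamma m$. Finally, $(4d+5)^{nm}\leq q_v^{\gamma m/2}$ by \eqref{eq: gamma}.
\end{proof}

By Lemma \ref{lem: local sums}, the series $\sigma_v':=\sum_{m\geq0}A_v(m)$ converges absolutely, and $\sigma'_v=1+O(q_v^{-1-\gamma/2})$. A change of variables in \eqref{eq: partial sums} shows that $\sigma_v(D,y)$ exists and that
\begin{equation}\label{eq: densities}
\sigma_v(D,y)=q_v^{\,n(D_v-E_v)-R(dD_v+M_v)}\,\sigma_v'.
\end{equation}
This proves the convergence statements in Theorem \ref{thm: asymptotic}.

\subsection{The major arcs}
Assume again that $y\in W$ and $\ell\geq2g$.

\begin{prop}\label{prop: major arcs}
We have $\sum_{\alpha\text{ major}}\mathcal{S}(\alpha)=\prod_v\sigma'_v+O(q^{-\gamma\ell/4})$.
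\end{prop}

\begin{proof}
For an effective divisor $Z=\sum Z_v\,v$ on $C$, put $A(Z):=\prod_vA_v(Z_v)$. Suppose that $\deg Z\leq h=\ell-2g$. Trivializing $L$ and $\cM$ by powers of the $\pi_v$, we obtain restriction maps
\[V\to\prod_v(\cO_v/\pi_v^{Z_v})^n,\qquad W\to\prod_v(\cO_v/\pi_v^{Z_v})^R.\]
Both are surjective by Riemann--Roch. By the surjectivity of the second, the characters $\psi\circ\alpha$ with $Z_\alpha=Z$ are exactly the products, over $v$ in the support of $Z$, of characters occurring in $A_v(Z_v)$. By the surjectivity of the first, $\mathcal{S}(\alpha)$ is the product of the corresponding local averages. The choice of $x^0$ only translates the variable in each average. Hence
\[\sum_{\alpha\text{ major}}\mathcal{S}(\alpha)=\sum_{\deg Z\leq h}A(Z).\]

By Lemma \ref{lem: local sums},
\[\sum_{Z\geq0}|A(Z)|\,q^{\gamma\deg Z/4}=\prod_v\sum_{m\geq0}|A_v(m)|\,q_v^{\gamma m/4}\leq\prod_v\big(1+O(q_v^{-1-\gamma/4})\big)\ll1.\]
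So the divisors of degree greater than $h$ contribute $O(q^{-\gamma h/4})$ to the complete sum $\sum_ZA(Z)=\prod_v\sigma'_v$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm: asymptotic}}
Put $\eta:=\min(\eta_1,\gamma/4)$. Inserting Propositions \ref{prop: minor arcs} and \ref{prop: major arcs} into \eqref{eq: orthogonality} gives
\[N(D,y)=q^{\dim V-\dim W}\Big(\prod_v\sigma_v'+O(q^{-\eta\ell})\Big).\]
By \eqref{eq: densities}, $\prod_v\sigma_v(D,y)=q^{n\ell-R\deg\cM}\prod_v\sigma'_v$. The theorem now follows from \eqref{eq: RR}.\qed

\section{Rational points}\label{sec: points}

Throughout this section, $X=\{F=0\}\subset\PP^{n-1}_K$ and $q$ satisfy the hypotheses of Theorem \ref{intro: points}. Put $a:=n-Rd$, and note that $a\geq3$.

\subsection{The rank of a smooth complete intersection}

\begin{lem}\label{lem: rank}
The hypotheses of Theorem \ref{thm: asymptotic} hold with $B=n-R+1$.
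\end{lem}

\begin{proof}
Let $\lambda\neq0$, say with $\lambda_1\neq0$. Since $q$ is prime to $d$, Euler's identity shows that $\lambda\cdot F$ vanishes on $\Crit(\lambda\cdot F)$. A nonzero point of this cone at which $F_2,\dots,F_R$ vanish would therefore be a singular point of $X$. So the cone has dimension at most $R-1$, and $\rk F\geq n-R+1$.

With $n_0:=(2d+1)R$, we have $B-2Rd=n-n_0+1\geq1$ and $n/(n-n_0+1)\leq n_0$. So the exponent in \eqref{eq: q large} is at most $2d^2(2d+1)R^2$.
\end{proof}

By homogeneity, $\sigma_v(D,0)=q_v^{aD_v}\sigma_v(0,0)$. Theorem \ref{thm: asymptotic} therefore gives
\begin{equation}\label{eq: homogeneous}
N(D,0)=q^{(n-R)(1-g)}\,\mathfrak{S}\,q^{a\deg D}+O\big(q^{(a-\eta)\deg D}\big),\qquad\mathfrak{S}:=\prod_v\sigma_v(0,0),
\end{equation}
where we may assume that $\eta\leq1$.

Every nonzero zero of $F$ is nonsingular. By the implicit function theorem, $\sigma_v(0,0)>0$ whenever the corresponding ball contains such a zero. If this holds at every place, then $\mathfrak{S}>0$ by absolute convergence.

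\subsection{The Hasse principle and weak approximation}

\begin{thm}\label{thm: weak approximation}
If $X(K_v)\neq\varnothing$ for every $v$, then $X(K)$ is nonempty and dense in $\prod_vX(K_v)$.
\end{thm}

\begin{proof}
Suppose that nonempty open sets $\mathcal{U}_v\subset X(K_v)$ are given at finitely many places. We may enlarge this set of places to a nonempty set $S$ as in \S\ref{sssec: setup}. For $v\in S$, choose a ball $\Omega_v$ around a representative of a point of $\mathcal{U}_v$. Take it so small that it does not contain $0$ and that all the zeros of $F$ in it represent points of $\mathcal{U}_v$.

For $v\notin S$, the ball $\cO_v^n$ contains a nonzero zero of $F$, because $X(K_v)\neq\varnothing$. Hence $\mathfrak{S}>0$. By \eqref{eq: homogeneous}, $N(D,0)>0$ when $D$ is a large multiple of a place outside $S$. Any vector that it counts represents a point of $X(K)$ lying in every $\mathcal{U}_v$.
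\end{proof}

\subsection{Points of given height}
The height of $x\in\PP^{n-1}(K)$ is $H(x):=\prod_vq_v^{-\ord_vx}$. Let $h_K$ be the class number of $K$, and $\zeta_K(s)=\prod_v(1-q_v^{-s})^{-1}$ its zeta function. Take $\Omega_v=\cO_v^n$ for all $v\in S$, and put
\begin{equation}\label{eq: constant}
c_X:=\frac{h_K\,q^{(n-R)(1-g)}\,\mathfrak{S}}{(q-1)\,\zeta_K(a)}.
\end{equation}

\begin{thm}\label{thm: Manin}
We have $\#\{x\in X(K)\mid H(x)=q^e\}=c_Xq^{ae}+O(q^{(a-\eta)e})$. The constant $c_X$ is positive if $X$ has a point over every completion of $K$.
\end{thm}

\begin{proof}
For a line bundle $L$ on $C$, let $N_1(L)$ be the number of nonzero $x\in H^0(L)^n$ with $F(x)=0$. Let $N_2(L)$ be the number of those whose coordinates generate $L$. Every $L$ is represented by a divisor disjoint from $S$. So for $L$ of degree $e$, formula \eqref{eq: homogeneous} gives
\[N_1(L)=q^{(n-R)(1-g)}\,\mathfrak{S}\,q^{ae}+O\big(q^{(a-\eta)e}\big).\]
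After enlarging the implied constant, this holds for all $e\in\mathbb{Z}$. Indeed, there are finitely many $L$ of each degree, and for $e<0$ we have $N_1(L)=0$ and $q^{ae}\leq q^{(a-\eta)e}$.

Sorting vectors by their divisor of common zeros gives $N_1(L)=\sum_{Z\geq0}N_2(L(-Z))$. By M\"obius inversion, and since $a-\eta>1$,
\[N_2(L)=\sum_{Z\geq0}\mu(Z)N_1(L(-Z))=\frac{q^{(n-R)(1-g)}\,\mathfrak{S}}{\zeta_K(a)}\,q^{ae}+O\big(q^{(a-\eta)e}\big).\]
A point of $X(K)$ of height $q^e$ is the same as an isomorphism class of line bundles $L$ of degree $e$ together with a vector counted by $N_2(L)$, taken up to $\Fq^\times$. There are $h_K$ classes in each degree, and the formula follows. The positivity of $\mathfrak{S}$ was noted after \eqref{eq: homogeneous}.
\end{proof}

\appendix

\section{Cones, degrees and exponential sums}\label{sec: appendix}

\subsection{Cones}

\begin{lem}\label{lem: cones}
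\leavevmode
\begin{enumerate}[(i)]
\item If $\phi:V'\to V$ is linear and $Y\subset V$ is a cone, then $\codim\phi^{-1}(Y)\leq\codim Y$. In particular, $c(\Phi\circ\phi)\leq c(\Phi)$ for every form $\Phi$ of degree $d$ on $V$.
\item Let $Y_b\subset\A^m$ be cut out by forms of positive degree whose coefficients are regular functions of a point $b$ of a Noetherian scheme. For each $c$, the set of $b$ with $\codim Y_b\leq c$ is closed.
\item If a system $F$ over $K$ has rank at least $B$, then so does its reduction at all but finitely many places.
\end{enumerate}
\end{lem}

\begin{proof}
Every irreducible component of a cone contains $0$, so the dimension of a cone is its dimension at $0$.

For (i), the set $\phi^{-1}(Y)$ is cut out in $V'\times Y$ by $\dim V$ equations that vanish at the origin. The second assertion holds because $\Crit(\Phi\circ\phi)$ contains $\phi^{-1}(\Crit\Phi)$.

Part (ii) is the upper semicontinuity of the local fibre dimension, applied along the zero section.

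For (iii), let $C^\circ\subset C$ be a dense open set on which $F$ is regular. By (ii), the condition $c(\lambda\cdot F)<B$ defines a closed subset of $C^\circ\times\PP^{R-1}$. Its image in $C^\circ$ is closed and omits the generic point, so it is finite.
\end{proof}

\subsection{Degrees}
For a closed subset $Y$ of affine space over $k$, let $\deg Y$ be the sum of the degrees of all its irreducible components. Parts (i) and (ii) below are proved in \cite{Hei83}, and part (iii) in \cite{LR15}.

\begin{lem}\label{lem: degrees}
\leavevmode
\begin{enumerate}[(i)]
\item We have $\deg(Y\cap Y')\leq\deg Y\cdot\deg Y'$.
\item The closure of the image of $Y$ under a linear map has degree at most $\deg Y$.
\item If $k=\overline{\mathbb{F}}_q$, then $Y$ has at most $\deg Y\cdot q^{\dim Y}$ points with coordinates in $\Fq$, whether or not $Y$ is defined over $\Fq$.
\end{enumerate}
\end{lem}

\subsection{Exponential sums}

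\begin{thm}[{\cite[Theorem 4]{Kat99}}]\label{thm: Katz}
Let $\Fq$ be any finite field of characteristic prime to $d$, and $\psi$ a nontrivial additive character of $\Fq$. Let $f\in\Fq[z_1,\dots,z_\nu]$ have degree at most $d$, and let $\Phi$ be its part of degree $d$. Then
\[\Big|\sum_{z\in\Fq^\nu}\psi(f(z))\Big|\leq(4d+5)^\nu\,q^{\nu-c(\Phi)/2}.\]
\end{thm}

The statement is trivial when $\Phi=0$. Otherwise it is Katz's theorem for the ambient variety $\PP^\nu$. Katz writes the exponent as $(\nu+1+\delta)/2$, where $\delta$ is the dimension of the singular locus of the hypersurface $\{\Phi=0\}\subset\PP^{\nu-1}$, with $\delta=-1$ if this locus is empty. By Euler's identity, $\delta=\nu-c(\Phi)-1$.

\end{document}
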